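\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,enumerate,hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Dcris}{\bD_{\mathrm{cris}}}
\newcommand{\DdR}{\bD_{\mathrm{dR}}}
\newcommand{\cyc}{\langle\chi_{\mathrm{cyc}}\rangle}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Gal}{\operatorname{Gal}}
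\newcommand{\rk}{\operatorname{rk}}
\newcommand{\df}{\operatorname{def}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\begin{document}

\title{\textbf{Bloch--Kato Selmer groups of Lubin--Tate twists at inert primes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a CM field and $p$ an odd prime, unramified in $K$, such that the primes of $K^+$ above $p$ are inert in $K$. Let $V$ be a $p$-adic Galois representation of $K$, of any dimension, which is finitely ramified and crystalline above $p$ with distinct Frobenius eigenvalues. We show that the dimension of the Bloch--Kato Selmer group of a generic critical Hecke twist of $V$ equals the evident lower bound coming from Greenberg's Selmer groups. For imaginary quadratic $K$ the same formula gives the rank of the analytic Selmer group over the Lubin--Tate character variety. If $V$ is moreover irreducible at $p$, then generic vanishing is equivalent to the weak Leopoldt conjecture. As an application we prove the Bloch--Kato dimension formula for almost all Lubin--Tate twists of every even symmetric power of a non-CM elliptic curve at an ordinary inert prime. The main ingredient is a local transversality theorem; no Euler system is used.
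\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{MSVW} Malcic, Steingart, Venjakob and Witzelsperger transferred the local $\varepsilon$-conjecture of Kato and Nakamura \cite{FK,Na} to $L$-analytic Lubin--Tate $(\varphi_L,\Gamma_L)$-modules, and they constructed $\varepsilon$-isomorphisms for the Lubin--Tate deformations of rank one modules. These deformations live over the character variety $\mathfrak{X}$ of Schneider and Teitelbaum \cite{ST}. Globally they arise when a motive over an imaginary quadratic field in which $p$ is inert is twisted by Hecke characters. The purpose of such a local theory is to study the Selmer groups and $L$-values of these twists.

On the local side, M.~Schneider and Steingart \cite{SS} have recently proved that analytic Iwasawa cohomology is perfect in any rank. On the global side, the first question is whether the Selmer groups in such a family vanish generically. This is predicted by the conjecture of Bloch and Kato \cite{BK,FPR}, and it is the torsion statement on which a main conjecture over $\mathfrak{X}$ has to rest. The results in this direction that we know of concern small rank and come from Euler systems: see \cite{Ru} for Hecke characters, \cite{BL} for modular forms and \cite{Ma} for $\mathrm{GU}(2,1)$. In this article we treat the global question for Galois representations of any rank, which need not be automorphic. We do not address the $\varepsilon$-conjecture itself.

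Let $K$ be a CM field of degree $2g$ with maximal real subfield $K^+$. Throughout we assume:
\begin{equation}\label{f:inert}
\text{$p$ is odd and unramified in $K$, and every prime of $K^+$ above $p$ is inert in $K$.}
\end{equation}
Let $\cG=\Gamma^+\times\Gamma^-$ be the Galois group of the composite of the cyclotomic $\Zp$-extension and the anticyclotomic $\Zp^g$-extension of $K$. Let $V$ be an $n$-dimensional $p$-adic representation of $G_{K,S}$, for a finite set $S$ of primes. We assume that $V$ is \emph{regular crystalline} at each $v\mid p$, i.e., crystalline with pairwise distinct eigenvalues of the linearised Frobenius. Then there are only finitely many tuples $U=(U_v)_{v\mid p}$ of $G_{K_v}$-stable subspaces of $V$. Each of them defines a Selmer module in the style of Greenberg \cite{Gr} over the Iwasawa algebra of $\cG$, whose rank we denote by $r_U$. We call
\[
\df(V):=\max_U\Big(r_U-\frac12\sum_{v\mid p}[K_v:\Qp]\dim U_v\Big)\ \geq 0
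\]
the \emph{defect} of $V$. A dimension count shows that it is a lower bound for the Bloch--Kato Selmer groups of generic critical twists of $V$. Our main result says that the bound is attained. We let the cyclotomic character have Hodge--Tate weight $1$.

\begin{thmA}[See Theorem \ref{thm:A}]
Let $\eta$ be a generic crystalline character of $\Gamma^-$, let $j\in\ZZ$, and assume that all Hodge--Tate weights of $V(\eta\cyc^j)$ at the embeddings in some CM type $\Sigma$ are $\leq0$. Then
\[
\dim H^1_f\big(K,V(\eta\cyc^j\chi)\big)\leq\df(V)
\]
for all but finitely many characters $\chi$ of $\Gamma^+$ of finite order. Equality holds if in addition all weights outside $\Sigma$ are $\geq1$.
\end{thmA}

Here ``generic'' means outside the zero set of a non-zero rigid analytic function. The conditions on the weights hold for any $V$ and $j$ as soon as the weights of $\eta$ are large in absolute value. If $K$ has one prime above $p$ and $V$ is absolutely irreducible there, then $\df(V)=0$ is precisely the weak Leopoldt conjecture \cite{PR95} for $V$ and $V^*(1)$ in our tower (Corollary \ref{cor:irr}). So in that case the generic vanishing of critical Selmer groups, which corresponds to the non-vanishing of $p$-adic $L$-functions, needs no further global input.

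Over an imaginary quadratic field we can move along $\mathfrak{X}$, and this removes both the genericity condition and the auxiliary character $\chi$. Let $t(W)$ be the number of positive Hodge--Tate weights of $W$, counted over both embeddings.

\begin{thmB}[See Theorem \ref{thm:B} and Corollary \ref{cor:an}]
Let $K$ be imaginary quadratic and $L=K\otimes\Qp$.
\begin{enumerate}[(i)]
\item Let $\delta_0$ and $\xi$ be de Rham characters of $\cG$ such that exactly one of the two weights of $\xi$ is zero. If $\df(V)=0$, then for all but finitely many $k\in\ZZ$ the representation $W=V(\delta_0\xi^k)$ satisfies
\begin{equation}\label{f:BK}
\dim H^1_f(K,W)=\max\big(0,\,t(W)-n\big).
\end{equation}
\item If $V$ is $L$-analytic at $p$, then the analytic Selmer group of its Lubin--Tate deformation has generic rank $\df(V)$.
\end{enumerate}
\end{thmB}

The defect can be computed in interesting cases of unbounded rank. Using the theorems of Newton and Thorne \cite{NT21,NT23} we obtain the following unconditional result.

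\begin{thmC}[See Theorem \ref{thm:C}]
Let $K$ be imaginary quadratic and let $f$ be a non-CM newform of weight $\geq2$ and level prime to $p$. Assume that $V_f|_{G_{\Qp}}$ is absolutely indecomposable and that the ratio of its two Frobenius eigenvalues is not a root of unity. Then $V=\Sym^{2m}V_f\otimes\det^{-m}$ has defect zero over $K$ for every $m\geq1$.
\end{thmC}

The hypotheses hold for every non-CM elliptic curve over $\QQ$ with good ordinary reduction at $p$, and nothing is assumed about the residual representation. In the situation of Theorem C the right hand side of \eqref{f:BK} equals $\operatorname{ord}_{s=0}L(W^*(1),s)$ for large $|k|$. Thus the Bloch--Kato conjecture on the order of vanishing holds for all but finitely many members of each sequence $V(\delta_0\xi^k)$. For the approach to the symmetric square by Euler systems see \cite{LZ}.

The idea of the proof is as follows. For a crystalline representation of an unramified field $L$, the idempotents of $L\otimes E$, where $E$ is the coefficient field, split cyclotomic Iwasawa cohomology over the fraction field of the Iwasawa algebra. For critical twists the Bloch--Kato subspaces are specialisations of the summands, much as in Kobayashi's plus/minus theory \cite{Ko}. We obtain one such splitting for each crystalline $\eta$. Global classes vary with $\eta$ as Iwasawa functions, but the splittings do not: we compute their derivative in $\eta$ and find a principal part with infinitely many non-zero Laurent coefficients. These coefficients are independent enough to show that \emph{every} submodule of semi-local Iwasawa cohomology is in general position to the splittings, as far as the local subrepresentations allow (Theorem \ref{thm:trans}).

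This can be seen as a version, for submodules of any rank, of the theorems on universal norms of Perrin-Riou \cite{PR00} and Berger \cite{Be05}, see also \cite{SS}; Lemma \ref{lem:sub} is modelled on Berger's argument. The description of principal parts and of extensions by locally analytic functions is due to Colmez \cite{Co08}, and it is also the main tool for rank one modules in \cite{MSVW}. The principle of proving independence by differentiating a relation is that of Ax \cite{Ax}.

Our method has definite limits. It gives nothing at split primes, the exceptional sets are not effective, and we do not prove the weak Leopoldt conjecture in general.

The article is arranged as follows. In Section \ref{sec:Iw} we construct the splitting and compare it with the Bloch--Kato condition. Section \ref{sec:first} contains the computation of its derivative, and Section \ref{sec:trans} the transversality theorem. We prove Theorems A and B in Section \ref{sec:Selmer} and Theorem C in Section \ref{sec:sym}. Two standard specialisation statements are collected in the Appendix.

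\section{Notation}

Let $E/\Qp$ be a finite extension with ring of integers $o$ and uniformiser $\varpi$ which contains all conjugates of $K$. Representations are $E$-linear, and we extend scalars tacitly when twisting by a character. We identify $\Hom(K,E)$ with $\coprod_{v\mid p}\Hom(K_v,E)$ and put $d_v=[K_v:\Qp]$. By \eqref{f:inert} complex conjugation acts on $K_v$ as $\Frob^{d_v/2}$; we write $\tau\mapsto\bar\tau$ for its action on embeddings. A \textbf{CM type} is a subset $\Sigma\subset\Hom(K,E)$ whose complement is $\bar\Sigma$. Composing with a power of Frobenius at each $v$ takes CM types to CM types.

We identify $\Gamma=\Gal(\Qp(\mu_{p^\infty})/\Qp)=\Delta\times\Gamma^+$ with $\Zp^\times=\mu_{p-1}\times(1+p\Zp)$, write $\sigma_a$ for the element corresponding to $a$, and let $\cyc$ be the projection to $1+p\Zp$. We put $\Lambda(\cG)=o[[\cG]][1/p]$ and $\Lambda=o[[\Gamma^+]][1/p]$. Galois groups act on these rings through $\gamma\mapsto[\gamma]^{-1}$, and specialisation at a character $\delta$ is the map $[\gamma]\mapsto\delta(\gamma)^{-1}$. It takes $V\otimes\Lambda(\cG)$ to $V(\delta)$.

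Let $\cR$ be the Robba ring over $E$ in the variable $Z$, with its cyclotomic actions of $\varphi$, $\psi$ and $\Gamma$. Let $\cE^\dagger\subset\cR$ be the field of bounded elements, $\cR^+\subset\cR$ the ring of power series and $t=\log(1+Z)$. Substituting $[\gamma]-1$ for $Z$, with $\gamma$ a generator of $\Gamma^+$, gives rings $\cE^\dagger(\Gamma^+)$, $\cR(\Gamma^+)$ and $\cH:=\cR^+(\Gamma^+)$. We shall use the three fields
\[
Q:=\Frac\Lambda\ \subset\ \FF:=\Frac\cH\ \subset\ \KK:=\Frac\cR(\Gamma^+).
\]
We view $\cH$ as the algebra of $\Delta$-invariant locally analytic distributions on $\Zp^\times$. It contains the element $\nabla$, which acts as $t\frac{d}{dt}$ on $\cR^\Delta$. For $h\in\cH$ and $i\in\ZZ$ put
\[
h[i]:=\int_{\Zp^\times}a^{-i-1}\,h(a).
\]
These numbers are bounded and multiplicative in $h$, and they vanish unless $i\equiv-1\bmod(p-1)$. On this residue class $h[i]$ is $p$-adically continuous in $i$, and it has only finitely many zeros if $h\neq0$.

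Let $\Xi$ be the group of characters $\Gamma^-\to o^\times$ which are crystalline at all $v\mid p$. Every integral vector $(k_\tau)$ with $k_{\bar\tau}=-k_\tau$ has a positive multiple which is the weight vector of some $\eta\in\Xi$: take a power of an everywhere unramified anticyclotomic Hecke character. Let $A$ be the affinoid algebra of the closed polydisc of radius $|\varpi|$ in the character variety of $\Gamma^-$. Then $\Xi$ is Zariski dense in $\operatorname{Sp}(A)$. A statement holds for \textbf{generic} $\eta$ if it holds for all $\eta\in\Xi$ outside the zero set of some non-zero element of $A$. For $g=1$ this excludes only finitely many $\eta$.

\section{Iwasawa cohomology of crystalline representations}\label{sec:Iw}

In this section and the next, $L$ is one of the fields $K_v$ and $d=d_v$. For $\tau\in\Hom(L,E)$ let $e_\tau\in L\otimes_{\Qp}E$ be the corresponding idempotent, and put $e_J=\sum_{\tau\in J}e_\tau$ for a set $J$ of embeddings.

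\subsection{The Colmez transform}
Let $LA(\Zp)$ be the space of locally analytic functions $\Zp\to E$. For $f\in\cR$ put $\Phi_f(x)=\operatorname{res}\big((1+Z)^{-x-1}f\,dZ\big)$. We recall the following from \cite{Co08}, see also \cite[\S4.4]{MSVW}.

\begin{lemma}\label{lem:Colmez}
The map $\Phi\colon\cR\to LA(\Zp)$ is continuous and surjective with kernel $\cR^+$. Moreover:
\begin{enumerate}[(i)]
\item $\Phi_{\psi f}(x)=\Phi_f(px)$ and $\Phi_{\varphi\psi f}=\mathbf{1}_{p\Zp}\Phi_f$.
\item $\Phi_{\sigma_af}(x)=a^{-1}\Phi_f(x/a)$.
\item If $z=\int_{\Zp}(1+Z)^y\mu(y)\in\cR^+$, then $\Phi_{fz}(x)=\int_{\Zp}\Phi_f(x-y)\mu(y)$.
\end{enumerate}
\end{lemma}

By (ii) an element $h\in\cH$ acts on the function $x^i$ on $\Zp^\times$ by the scalar $h[i]$.

\subsection{The kernel of $\psi$}
For a representation $W$ of $G_L$ let $\bD^\dagger(W)$ and $\bD(W)$ be its cyclotomic $(\varphi,\Gamma)$-modules over $L\otimes_{\Qp}\cE^\dagger$ and $L\otimes_{\Qp}\cR$. The idempotents $e_\tau$ commute with $\Gamma$ and are permuted cyclically by $\varphi$. Hence they act on
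\[
P(M):=(M^{\psi=0})^\Delta
\]
for any $(\varphi,\Gamma)$-module $M$. We need the following known results.

\begin{theorem}\label{thm:known}
Let $B$ be an affinoid algebra over $E$.
\begin{enumerate}[(i)]
\item For a $(\varphi,\Gamma)$-module $M$ over $L\otimes\cR_B$, the module $P(M)$ is finitely generated and projective over $\cR_B(\Gamma^+)$. Its formation commutes with passage to quotients of $B$.
\item For a representation $W$ of $G_L$ over $B$ there is a natural map $H^1(L,W\hat\otimes\Lambda)\to\bD(W)^{\psi=1,\Delta}$, compatible with base change. For $B=E$ it is an isomorphism onto $\bD^\dagger(W)^{\psi=1,\Delta}$.
\item For $B=E$ the map $1-\varphi$ induces isomorphisms
\[
\cE^\dagger(\Gamma^+)\otimes_\Lambda H^1(L,W\otimes\Lambda)\cong P(\bD^\dagger(W)),\qquad
\cR(\Gamma^+)\otimes_\Lambda H^1(L,W\otimes\Lambda)\cong P(\bD(W)).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For (i) see \cite[Thm.~3.1.1]{KPX}, noting that $P(M)$ is a direct summand of the $B$-module $M$. For (ii) see \cite[\S4.4]{KPX} and \cite{CC}. For (iii) apply \cite[\S V.1]{Co10} to the induction of $W$ to $G_{\Qp}$; see also \cite[Prop.~4.3.8]{KPX}.
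\end{proof}

We put $H(W):=Q\otimes_\Lambda H^1(L,W\otimes\Lambda)$. This is an exact functor, and $\dim_QH(W)=d\dim W$.

\subsection{The splitting}
Let $W$ be crystalline, $D=\Dcris(W)$ and $N=\cR\otimes_ED$. On $N$ we have $\varphi=\varphi\otimes\varphi$ and $\psi=\psi\otimes\varphi^{-1}$. By \cite{Be02} there is an $s\geq0$ with $t^sN\subseteq\bD(W)\subseteq t^{-s}N$. Since $(\nabla-j)t^jN\subseteq t^{j+1}N$, these inclusions become isomorphisms after applying $\KK\otimes P(-)$. Together with the Mellin transform $\cR(\Gamma^+)\cong P(\cR)$, which maps $\cH$ onto $P(\cR^+)$, this gives an $L\otimes E$-linear identification
\begin{equation}\label{f:ident}
\KK\otimes_{\cR(\Gamma^+)}P(\bD(W))=\KK\otimes_ED .
\end{equation}
For $z\in\bD(W)^{\psi=1,\Delta}$ let $\cL(z)\in\KK\otimes D$ be the image of $(1-\varphi)z$. This is a form of Perrin-Riou's regulator. By Theorem \ref{thm:known}(iii) it induces an isomorphism $\KK\otimes_QH(W)\cong\KK\otimes D$, by which we let the $e_\tau$ act on the left hand side.

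\begin{lemma}\label{lem:plus}
For $z\in\bD(W)^{\psi=1,\Delta}$ there is a non-zero $\theta\in\cH$ with $\theta z\in\cR^+\otimes D$. In particular $\cL(z)\in\FF\otimes D$.
\end{lemma}

\begin{proof}
After multiplying by $\prod_{j=1}^s(\nabla+j)$ we have $z\in N^{\psi=1}$, so that $\varphi^{-1}\Phi_z(px)=\Phi_z(x)$. The $i$-th Taylor coefficient of $\Phi_z$ at $0$ is then killed by $\varphi-p^i$, hence it is zero for large $i$. So $\Phi_z$ is a polynomial near $0$, and by the functional equation on all of $\Zp$. Since $\nabla+i+1$ kills $x^i$, we conclude by Lemma \ref{lem:Colmez}.
\end{proof}

\begin{proposition}\label{prop:split}
The $e_\tau$ preserve $H(W)$. Thus $H(W)=\bigoplus_\tau e_\tau H(W)$, functorially in $W$, and each summand has dimension $\dim W$ over $Q$.
\end{proposition}

\begin{proof}
Consider the matrix of $e_\tau$ in a basis of $H(W)$. Its entries lie in $\FF$ by Lemma \ref{lem:plus}, and in $\cE^\dagger(\Gamma^+)$ by Theorem \ref{thm:known}(iii). An element of $\FF\cap\cE^\dagger(\Gamma^+)$ is a meromorphic function on the open disc without poles near the boundary. After multiplication by a polynomial it therefore lies in $\cH\cap\cE^\dagger(\Gamma^+)=\Lambda$. So the entries lie in $Q$.
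\end{proof}

\begin{lemma}\label{lem:sub}
Let $D'\subseteq D$ be a $\varphi$-stable $L\otimes E$-submodule. There is a subrepresentation $U\subseteq W$ with $\Dcris(U)\subseteq D'$ such that every $z\in H(W)$ with $\cL(z)\in\FF\otimes D'$ lies in $H(U)$.
\end{lemma}

\begin{proof}
Put $N'=\cR\otimes D'$. Then $\bD^\dagger(W)\cap N'[1/t]$ is a $(\varphi,\Gamma)$-stable submodule of an \'etale module over $L\otimes\cE^\dagger$. Hence it is \'etale, and equal to $\bD^\dagger(U)$ for some $U\subseteq W$. Taking $\Gamma$-invariants in $\bD(U)[1/t]\subseteq N'[1/t]$ gives $\Dcris(U)\subseteq D'$.

We may assume $z\in\bD^\dagger(W)^{\psi=1,\Delta}$. If $\cL(z)\in\FF\otimes D'$, then the image of $(1-\varphi)z$ in the projective module $P(t^{-s}N/t^{-s}N')$ is torsion, hence zero. So $(1-\varphi)z\in\bD^\dagger(U)$, and $z$ maps to zero in $H(W/U)$ by Theorem \ref{thm:known}(iii).
\end{proof}

\subsection{The dual exponential map}
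A subspace of $H(W)$ can be specialised at a character $\delta$ of $\Gamma^+$: we take its preimage in $H^1(L,W\otimes\Lambda)$ and the span of the image of this in $H^1(L,W(\delta))$. Given finitely many subspaces, this operation preserves their dimensions and intersections for all but finitely many $\delta$, because $\Lambda$ is a principal ideal domain.

\begin{proposition}\label{prop:exp}
Let $W$ be crystalline, $j\in\ZZ$, and let $J$ be a set of embeddings at which all weights of $W(j)$ are $\leq0$. Let $\chi$ be a character of $\Gamma^+$ of conductor $p^m$, with $m$ sufficiently large, and put $\delta=\cyc^j\chi$ and $J'=J\circ\Frob^{-m}$. Then $H^1_f(L,W(\delta))$ is contained in the specialisation of $(1-e_{J'})H(W)$ at $\delta$.
\end{proposition}

\begin{proof}
We have $W(\delta)=W(j)(\chi')$ for a character $\chi'$ of $\Gamma$ of conductor $p^m$. Twisting identifies $\bD(W)$ with $\bD(W(j))$, compatibly with $\varphi$, $\psi$ and the $e_\tau$. Let $L_m=L(\mu_{p^m})$ and consider, for large $m$, the localisation map
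\[
\iota_m=\varphi^{-m}\colon\ \bD^\dagger(W(j))^{\psi=1}\longrightarrow L_m((t))\otimes_L\Dcris(W(j)).
\]
By the reciprocity law \cite[Thm.~IV.2.1]{CC}, the image under $\exp^*$ of the specialisation $z_\delta$ of $z$ is a non-zero multiple of the coefficient of $t^0$ in $\iota_m(z)$, projected to the $\chi'^{-1}$-eigenspace of $\Gal(L_m/L)$. Now
\[
\iota_m(z)=\iota_m\big((1-\varphi)z\big)+\iota_{m-1}(z).
\]
The last term has coefficients in $L_{m-1}\otimes_L\Dcris(W(j))$, so it does not contribute to this eigenspace. Since $e_J\iota_m=\iota_me_{J'}$, we see that $e_{J'}(1-\varphi)z=0$ implies $e_J\exp^*(z_\delta)=0$.

Hence the specialisation of $(1-e_{J'})H(W)$ lies in the kernel of $e_J\exp^*$, and it has codimension $|J|\dim W$ in $H^1(L,W(\delta))$. On the other hand $\Dcris(W(\delta)^*(1))=0$, so $\exp^*$ maps onto $\Fil^0\DdR(W(\delta))$ by \cite[\S3]{BK}. This space contains $e_J\DdR(W(\delta))$ by the assumption on the weights. So the kernel of $e_J\exp^*$ has the same codimension, and the two subspaces coincide. Finally, $\exp^*$ vanishes on $H^1_f$.
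\end{proof}

\section{First order deformations}\label{sec:first}

\subsection{Anticyclotomic tangent vectors}
We write $E[\epsilon]$ for the ring of dual numbers. Fix $\ell\in\cR$ with
\[
\Phi_\ell(x)=\mathbf{1}_{\Zp^\times}(x)\,x^{-1}.
\]
A superscript $-$ denotes the $(-1)$-eigenspace of complex conjugation.

\begin{lemma}\label{lem:tangent}
Let $\tau\in\Hom(L,E)$, where $L=K_v$, and put $C=e_\tau-e_{\bar\tau}$. There is a homomorphism $c_\tau\colon\Gamma^-\to E$ with the following properties.
\begin{enumerate}[(i)]
\item It vanishes on $G_{K_{v'}}$ for all $v'\mid p$ different from $v$.
\item The $(\varphi,\Gamma)$-module of the character $1+\epsilon c_\tau\colon G_L\to E[\epsilon]^\times$ has a basis $\be$ over $L\otimes\cR[\epsilon]$ with $\varphi(\be)=(1+\epsilon C\ell)\be$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be a topological generator of $\Gamma$. The function $\Phi_\ell$ is $\Gamma$-invariant by Lemma \ref{lem:Colmez}(ii), so $(\gamma-1)(C\ell)\in L^-\otimes\cR^+$. On this space $\varphi-1$ is bijective: on the constants because $\Frob^{d/2}=-1$ on $L^-$, and on $L^-\otimes Z\cR^+$ because $\sum_{i\geq0}\varphi^i$ converges there. Thus $(\gamma-1)(C\ell)=(\varphi-1)b$ for some $b\in L^-\otimes\cR^+$.

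The pair $(C\ell,b)$ is a cocycle in the Herr complex of the trivial representation, and conjugation changes its sign. Its class is an element $c\in\Hom(G_L,E)^-$ which satisfies (ii). It remains to note that, by class field theory, restriction is an isomorphism
\[
\Hom(\Gamma^-,E)\cong\bigoplus_{v'\mid p}\Hom(o_{K_{v'}}^\times,E)^-=\bigoplus_{v'\mid p}\Hom(G_{K_{v'}},E)^- .\qedhere
\]
\end{proof}

\subsection{The derivative of the splitting}
The next proposition is the central computation of the article. Let $W$ be a crystalline representation of $G_L$ and $D=\Dcris(W)$. Let $J\subset\Hom(L,E)$ be a subset with $\tau\in J$ and $\bar\tau\notin J$, and put $e'=1-e_J$ and $W_\epsilon=W\otimes(1+\epsilon c_\tau)$.

Suppose that $\tilde z\in\bD(W_\epsilon)^{\psi=1,\Delta}$ has a reduction $z\in\bD(W)$ with $e'\cL(z)=0$. Then
\[
e'(1-\varphi)\tilde z=\epsilon\dot z
\]
for a unique $\dot z\in P(\bD(W))$, which we regard as an element of $\KK\otimes D$ by \eqref{f:ident}.

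\begin{proposition}\label{prop:key}
Let $\lambda\colon\FF\otimes D\to\FF$ be a linear form with $\lambda=\lambda e'$, extended $\KK$-linearly. If $\lambda(\dot z)\in\FF$, then
\[
\lambda\big(\varphi^je_\tau\cL(z)\big)=0\qquad\text{for all }j\in\ZZ,
\]
where $\varphi$ acts on the factor $D$.
\end{proposition}

\begin{proof}
\emph{Step 1: a functional equation.} We have $\bD(W_\epsilon)\subseteq t^{-s}N[\epsilon]\be$. Since $\nabla\be$ is divisible by $\epsilon$, the operator $(\nabla+j)^2$ maps $t^{-j}N[\epsilon]\be$ into $t^{1-j}N[\epsilon]\be$. Neither the hypothesis nor the conclusion changes if $\tilde z$ or $\lambda$ is multiplied by a non-zero element of $\cH$. Using also Lemma \ref{lem:plus}, we may therefore assume that
\[
\tilde z=(z+\epsilon w)\,\varphi(\be),\qquad z\in\cR^+\otimes D,\quad w\in N,
\]
that $\lambda$ has coefficients in $\cH$, and that $\lambda(\dot z)\in\cH$. We have $\psi(\tilde z)=(\psi z+\epsilon\psi w)\be$ and $\be=(1-\epsilon C\ell)\varphi(\be)$. Hence $\psi\tilde z=\tilde z$ gives
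\[
\psi z=z,\qquad \psi w-w=C\ell z,\qquad \dot z=e'(1-\varphi\psi)w .
\]
Write $z=\int_{\Zp}(1+Z)^y\mu(y)$ with a $D$-valued distribution $\mu$. Its restriction $\nu$ to $\Zp^\times$ is $\cL(z)\in\cH\otimes D$, so $e'\nu=0$. By Lemma \ref{lem:Colmez} the function $F=\Phi_w\in LA(\Zp)\otimes D$ satisfies
\begin{equation}\label{f:FE}
F(x)=\varphi^{-1}F(px)-C\,I(x),\qquad\text{where}\quad I(x)=\int_{x+\Zp^\times}\frac{\mu(y)}{x-y},
\end{equation}
and we have $\Phi_{\dot z}=\mathbf{1}_{\Zp^\times}\,e'F$.

\emph{Step 2: the solution on $p\Zp$.} For $x\in p\Zp$ we have $I(x)=-\sum_{i\geq0}\nu[i]x^i$. Let $\sum_{i\geq0}F_ix^i$ be the Taylor series of $F$ at $0$. For large $i$, equation \eqref{f:FE} yields
\[
F_i=(1-p^i\varphi^{-1})^{-1}C\,\nu[i].
\]
In particular the $F_i$ are bounded, so the Taylor series converges on $p\Zp$. Its sum satisfies \eqref{f:FE} on $p\Zp$ and agrees with $F$ near $0$. Hence it agrees with $F$ on all of $p\Zp$.

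\emph{Step 3: the solution on $\Zp^\times$.} The distribution $e'\mu$ is supported on $p\Zp$. So for $x\in\Zp^\times$ we have
\[
e'I(x)=\sum_{i\geq0}x^{-i-1}\int_{p\Zp}y^i\,e'\mu(y),
\]
which involves only negative powers of $x$. As $e'$ commutes with $C$, it follows from \eqref{f:FE} and Step 2 that $\Phi_{\dot z}$ is given on $\Zp^\times$ by a Laurent series whose coefficients tend to zero. For large $i$ the coefficient of $x^i$ is
\begin{equation}\label{f:coeff}
e'p^i\varphi^{-1}F_i=\sum_{j\geq1}p^{ij}\,e'\varphi^{-j}C\,\nu[i].
\end{equation}

\emph{Step 4: independence.} By assumption $\lambda(\dot z)$ lies in $\cH=P(\cR^+)$, so its Colmez transform is zero. The algebra $\cH$ acts termwise on our Laurent series, and such a series is zero if it vanishes on $\Zp^\times$. Put $h_j=\lambda(\varphi^{-j}C\nu)\in\cH$. Then \eqref{f:coeff} gives
\begin{equation}\label{f:rel}
\sum_{j\geq1}p^{ij}\,h_j[i]=0\qquad\text{for all large }i .
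\end{equation}
There is a constant $\kappa$ with $|h_j[i]|\leq\kappa^j$ for all $i$ and all $j\geq1$. Suppose that not all $h_j$ vanish, and let $j_0\geq1$ be minimal with $h_{j_0}\neq0$. Choose $i_0$ with $h_{j_0}[i_0]\neq0$. Divide \eqref{f:rel} by $p^{ij_0}$, take $i=i_0+(p-1)p^r$ and let $r\to\infty$. The first term tends to $h_{j_0}[i_0]$ and the sum of the others tends to $0$, a contradiction.

So $h_j=0$ for all $j\geq1$, and then for all $j\in\ZZ$ by the Cayley--Hamilton theorem. Finally $C\nu=e_\tau\nu$, because $\bar\tau\notin J$.
\end{proof}

\section{Transversality}\label{sec:trans}

\begin{definition}
A crystalline representation $W$ of $G_{K_v}$ is \textbf{regular} if the eigenvalues of $\varphi^{d_v}$ on $e_\tau\Dcris(W)$ are pairwise distinct and lie in $E$. This does not depend on $\tau$.
\end{definition}

\begin{remark}\label{rem:algebra}
Let $W$ be regular and let $\Dcris(W)=\bigoplus_\alpha D_\alpha$ be the decomposition into eigenspaces of $\varphi^{d_v}$. The operators $\varphi^je_\tau$ span the algebra $\prod_\alpha\End_E(D_\alpha)$. In particular $W$ has only finitely many subrepresentations.
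\end{remark}

\begin{proof}
Their span is an algebra which contains the projections to the $D_\alpha$. Each $D_\alpha$ is the direct sum of the lines $e_\tau D_\alpha$, and these are permuted cyclically by $\varphi$.
\end{proof}

In this section $V=(V_v)_{v\mid p}$ is a tuple of regular crystalline representations of the groups $G_{K_v}$, of arbitrary dimensions. Subobjects $U=(U_v)$ and quotients are formed componentwise. For $\eta\in\Xi$ we put
\[
H_\eta(U)=\bigoplus_{v\mid p}H(U_v(\eta)),\qquad h(U)=\frac12\sum_{v\mid p}d_v\dim U_v .
\]
By Proposition \ref{prop:split} we have $\dim_Qe_\Sigma H_\eta(U)=h(U)$ for every CM type $\Sigma$.

\begin{theorem}\label{thm:trans}
Let $G$ be any $\Lambda(\cG)$-submodule of $\bigoplus_{v\mid p}H^1(K_v,V_v\otimes\Lambda(\cG))$, and let $G_\eta\subseteq H_\eta(V)$ be the $Q$-span of its specialisation at $\eta$. For generic $\eta$ and every CM type $\Sigma$ we have
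\[
\dim_Q\big(G_\eta\cap e_\Sigma H_\eta(V)\big)=\max_{U\subseteq V}\Big(\dim_Q\big(G_\eta\cap H_\eta(U)\big)-h(U)\Big).
\]
\end{theorem}

We fix $\Sigma$ and put $e'=e_{\bar\Sigma}$ and $X_\eta=G_\eta\cap e_\Sigma H_\eta(V)$. Thus $X_\eta$ is the kernel of $e'$ on $G_\eta$. The theorem will follow by d\'evissage from the next lemma.

\begin{lemma}\label{lem:step}
For generic $\eta$ there is a $U\subseteq V$ with $X_\eta\subseteq H_\eta(U)$ and $e'H_\eta(U)\subseteq e'G_\eta$.
\end{lemma}

\begin{proof}
Let $V_v\otimes A$ be the twist by the tautological character of $\Gamma^-$. By Theorem \ref{thm:known} the operator $e'(1-\varphi)$ defines a map
\[
\pi\colon G\longrightarrow\mathcal{P}:=\bigoplus_{v\mid p}e'P\big(\bD(V_v\otimes A)\big)
\]
into a finitely generated projective module over the domain $\cR_A(\Gamma^+)$. Let $\rho$ be maximal such that $\omega=\pi(z_1)\wedge\dots\wedge\pi(z_\rho)$ is non-zero for some $z_1,\dots,z_\rho\in G$. Then
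\begin{equation}\label{f:wedge}
\pi(z)\wedge\omega=0\qquad\text{for all }z\in G .
\end{equation}
Write $\bigwedge^\rho\mathcal{P}$ as a direct summand of a free module. Some Laurent coefficient of some coordinate of $\omega$ is a non-zero element of $A$. So $\omega$ has a non-zero specialisation at generic $\eta$. We fix such an $\eta$.

Let $\lambda=(\lambda_v)$ be an $\FF$-linear form on $\bigoplus_v\FF\otimes\Dcris(V_v(\eta))$ with $\lambda=\lambda e'$ which vanishes on $\cL(G_\eta)$. Let $x=(x_v)\in X_\eta$. We claim that
\begin{equation}\label{f:claim}
\lambda_v\big(\varphi^je_\tau\cL(x_v)\big)=0\qquad\text{for all }v\mid p,\ \tau\in\Hom(K_v,E),\ j\in\ZZ .
\end{equation}
This is trivial for $\tau\notin\Sigma$, so let $\tau\in\Sigma$. As $\Lambda(\cG)\to\Lambda$ is surjective, we may assume after scaling that $x$ is the specialisation of an element $z\in G$. We specialise along the map $A\to E[\epsilon]$ given by the character $\eta(1+\epsilon c_\tau)$ of Lemma \ref{lem:tangent}. Since $e'x=0$, the element $\pi(z)$ becomes $\epsilon\dot x$ for some $\dot x=(\dot x_{v'})$. By \eqref{f:wedge} the wedge product of $\dot x$ with the specialisation of $\omega$ at $\eta$ vanishes. Hence $\dot x$ lies in the $\KK$-span of $e'\cL(G_\eta)$, and so
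\[
\sum_{v'\mid p}\lambda_{v'}(\dot x_{v'})=0 .
\]
At $v'\neq v$ the deformation is trivial. There $\dot x_{v'}$ lies in $e'\cL\big(\bD(V_{v'}(\eta))^{\psi=1,\Delta}\big)$, so that $\lambda_{v'}(\dot x_{v'})\in\FF$ by Lemma \ref{lem:plus}. It follows that $\lambda_v(\dot x_v)\in\FF$, and Proposition \ref{prop:key} gives \eqref{f:claim}.

Let $D'_v\subseteq\Dcris(V_v(\eta))$ be the sum of those $D_\alpha$ in which $\cL(x_v)$ has a non-zero component for some $x\in X_\eta$. By \eqref{f:claim} and Remark \ref{rem:algebra}, every $\lambda$ as above vanishes on $\FF\otimes D'_v$. Lemma \ref{lem:sub} attaches to $D'_v$ a subrepresentation of $V_v(\eta)$, which we write as $U_v(\eta)$. Then $X_\eta\subseteq H_\eta(U)$, and every $\lambda$ vanishes on $\cL(H_\eta(U))$. Since $\cL$ is an isomorphism after extending scalars to $\FF$, this means that $e'H_\eta(U)\subseteq e'G_\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trans}]
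The idempotent $e'$ maps $G_\eta\cap H_\eta(U)$ to a space of dimension $h(U)$, with kernel contained in $X_\eta$. This proves the inequality $\geq$.

For the other inequality we use induction on $\sum_v\dim V_v$. There are finitely many $U$. So for generic $\eta$ both Lemma \ref{lem:step} and the assertion for the images of $G$ in all proper quotients of $V$ are valid. If $X_\eta=0$, we take $U=0$. Otherwise the tuple $U$ given by the lemma is non-zero. Let $\bar G_\eta$ be the image of $G_\eta$ in $H_\eta(V/U)$. The inclusion $e'H_\eta(U)\subseteq e'G_\eta$ shows that $\dim e'G_\eta=h(U)+\dim e'\bar G_\eta$. Hence
\[
\dim X_\eta=\dim G_\eta-\dim e'G_\eta=\Big(\dim\big(G_\eta\cap H_\eta(U)\big)-h(U)\Big)+\Big(\dim\bar G_\eta-\dim e'\bar G_\eta\Big).
\]
By induction the last bracket equals $\dim(\bar G_\eta\cap H_\eta(U'/U))-h(U'/U)$ for some $U'\supseteq U$. The sum of the two brackets is then $\dim(G_\eta\cap H_\eta(U'))-h(U')$.
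\end{proof}

\section{Selmer groups}\label{sec:Selmer}

From now on $S$ is a finite set of primes containing those above $p$, and $V$ is an $n$-dimensional representation of $G_{K,S}$ which is regular crystalline at each $v\mid p$.

\subsection{The defect}

\begin{definition}
For a tuple $U=(U_v)$ of $G_{K_v}$-stable subspaces of $V$ and a character $\delta$ of $\cG$ put
\[
\Sel_U(V(\delta))=\ker\Big(H^1(G_{K,S},V(\delta))\to\bigoplus_{v\mid p}H^1\big(K_v,(V/U_v)(\delta)\big)\Big).
\]
Let $r_U=r_U(V)$ be the rank of the $\Lambda(\cG)$-module $\Sel_U(V\otimes\Lambda(\cG))$ defined in the same way. The \textbf{defect} of $V$ is $\df(V)=\max_U\,(r_U-h(U))$.
\end{definition}

We fix a non-zero element $\mathfrak{f}\in\Lambda(\cG)$ as in Lemma \ref{lem:generic} of the Appendix, and we call $\delta$ \textbf{good} if $\mathfrak{f}$ does not vanish at $\delta$.

\begin{lemma}\label{lem:dual}
We have $\df(V)=\df(V^*(1))$. The terms $r_U-h(U)$ for $U=V$ and for $U=0$ are the ranks of $H^2(G_{K,S},V\otimes\Lambda(\cG))$ and of $H^2(G_{K,S},V^*(1)\otimes\Lambda(\cG))$, respectively.
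\end{lemma}

\begin{proof}
Let $U^\perp$ be the annihilator of $U$ in $V^*(1)$. At a good $\delta$ the local conditions attached to $U$ have total dimension $2h(U)$, and their orthogonal complements are those attached to $U^\perp$. Poitou--Tate duality and the global Euler characteristic formula give
\[
r_U(V)-r_{U^\perp}(V^*(1))=2h(U)-gn=h(U)-h(U^\perp).
\]
This proves the first claim and reduces the case $U=0$ to the case $U=V$. The latter is the Euler characteristic formula, as $h(V)=gn$.
\end{proof}

\begin{corollary}\label{cor:irr}
Assume that $K$ has a single prime above $p$ and that $V$ is irreducible there. Then $\df(V)=0$ if and only if the two modules in Lemma \ref{lem:dual} are torsion. For this it suffices that $H^2(G_{K,S},V(\delta_1))=H^2(G_{K,S},V^*(1)(\delta_2))=0$ for some characters $\delta_1,\delta_2$ of $\cG$.
\end{corollary}

\begin{proof}
Only $U=0$ and $U=V$ occur, and $H^2$ commutes with specialisation.
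\end{proof}

\subsection{Generic Hecke twists}

\begin{lemma}\label{lem:lower}
Let $\delta$ be a good de Rham character. If the weights of $V(\delta)$ are $\leq0$ on a CM type $\Sigma$ and $\geq1$ on $\bar\Sigma$, then $\dim H^1_f(K,V(\delta))\geq\df(V)$.
\end{lemma}

\begin{proof}
Exactly half of the weights of each $U_v(\delta)$ are positive. So $\bigoplus_vH^1_f(K_v,U_v(\delta))$ has codimension $h(U)$ in $\bigoplus_vH^1(K_v,U_v(\delta))$. Since $\delta$ is good, $\Sel_U(V(\delta))$ has dimension $r_U$ and maps to the latter space, and there is no condition at the primes of $S$ not dividing $p$. Hence $H^1_f(K,V(\delta))$ has dimension at least $r_U-h(U)$.
\end{proof}

\begin{theorem}\label{thm:A}
For generic $\eta\in\Xi$ the following holds. Let $j\in\ZZ$ and let $\Sigma$ be a CM type on which all weights of $V(\eta)(j)$ are $\leq0$. Then
\[
\dim H^1_f\big(K,V(\eta\cyc^j\chi)\big)\leq\df(V)
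\]
for all but finitely many characters $\chi$ of $\Gamma^+$ of finite order. If all weights on $\bar\Sigma$ are $\geq1$, then equality holds for all but finitely many $\chi$.
\end{theorem}

\begin{proof}
Let $G$ be the image of $H^1(G_{K,S},V\otimes\Lambda(\cG))$ under localisation above $p$. We take $\eta$ such that Theorem \ref{thm:trans} applies and such that $\mathfrak{f}$ has a non-zero specialisation in $\Lambda$. By Lemma \ref{lem:generic} we have $\dim(G_\eta\cap H_\eta(U))=r_U-r_0$. Therefore
\begin{equation}\label{f:dimX}
\dim\big(G_\eta\cap e_{\Sigma'}H_\eta(V)\big)=\df(V)-r_0\qquad\text{for every CM type }\Sigma' .
\end{equation}
For almost all $\chi$ the character $\delta=\eta\cyc^j\chi$ is good. Then the localisation map on $H^1(G_{K,S},V(\delta))$ has a kernel of dimension $r_0$, and its image is the specialisation of $G_\eta$. Let $p^m$ be the conductor of $\chi$ and put $\Sigma'=\bar\Sigma\circ\Frob^{-m}$. By Proposition \ref{prop:exp} the image of $H^1_f(K,V(\delta))$ lies in the specialisation of $G_\eta\cap e_{\Sigma'}H_\eta(V)$, again for almost all $\chi$. So \eqref{f:dimX} gives the upper bound. The lower bound is Lemma \ref{lem:lower}.
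\end{proof}

\subsection{The Lubin--Tate deformation}\label{sec:LT}
Let $K$ be imaginary quadratic and let $\sigma,\bar\sigma$ be the two embeddings of $L=K\otimes\Qp$. We call a character of $\cG$ \textbf{analytic} if its Sen weight at $\bar\sigma$ is zero. Equivalently, its restriction to the open subgroup $1+po_L\subseteq\cG$ is locally $L$-analytic with respect to $\sigma$.

Let $\mathfrak{X}$ be the variety of locally $L$-analytic characters of $1+po_L\cong o_L$. By \cite{ST} it is an increasing union of affinoids which become closed discs over $\mathbb{C}_p$. Let $a$ be the index of $1+po_L$ in $\cG$. A point $x\in\mathfrak{X}$ defines the analytic character $\delta_x\colon\gamma\mapsto x(\gamma^a)$ of $\cG$. Every analytic character arises in this way, because characters of $\cG\cong\Zp^2$ have $a$-th roots.

\begin{theorem}\label{thm:B}
Let $\delta_0$ be a de Rham character of $\cG$, and let $\xi$ be an analytic de Rham character whose weight at $\sigma$ is negative. Put $W_k=V(\delta_0\xi^k)$.
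\begin{enumerate}[(i)]
\item We have $\dim H^1_f(K,W_k)\leq\df(V)$ for $k\gg0$, with equality if all weights of $V(\delta_0)$ at $\bar\sigma$ are $\geq1$.
\item If $\df(V)=0$, then $\dim H^1_f(K,W_k)=\max(0,t(W_k)-n)$ for all but finitely many $k\in\ZZ$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) For $x\in\mathfrak{X}$ put $W_x=V(\delta_0\delta_x)$ and $W'_x=W_x^*(1)$. The weights of $W'_x$ at $\bar\sigma$ do not depend on $x$; let $q$ be the number of those which are $\leq0$. We call $x$ \emph{admissible} if $\delta_0\delta_x$ is good and de Rham and all weights of $W_x$ at $\sigma$ are $\leq0$. For such $x$, both $H^1(L,W'_x)/H^1_f(L,W'_x)$ and $\Fil^0\DdR(W'_x)=e_{\bar\sigma}\Fil^0\DdR(W'_x)$ have dimension $q$. Let $\rho(x)$ be the rank of
\[
\exp^*\circ\operatorname{loc}_p\colon\ H^1(G_{K,S},W'_x)\longrightarrow\Fil^0\DdR(W'_x).
\]
By Poitou--Tate duality, $\dim H^1_f(K,W_x)-r_0$ is the dimension of the cokernel of $H^1(G_{K,S},W'_x)\to H^1(L,W'_x)/H^1_f(L,W'_x)$. Hence
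\begin{equation}\label{f:PT}
\dim H^1_f(K,W_x)\leq r_0+q-\rho(x).
\end{equation}
Equality holds if $\Dcris(W_x)=0$, for then the kernel of $\exp^*$ is $H^1_f(L,W'_x)$.

We first find one point at which $\rho$ is large. Let $b$ be the weight of $\delta_0$ at $\bar\sigma$. Choose a generic $\eta\in\Xi$ whose weight $k_0$ at $\bar\sigma$ is large and positive, and then a character $\chi$ of $\Gamma^+$ of large finite order. The character $\eta\cyc^{b-k_0}\chi$ has weight $b$ at $\bar\sigma$ and weight $b-2k_0$ at $\sigma$. So it equals $\delta_0\delta_{x_1}$ for an admissible point $x_1$ with $\Dcris(W_{x_1})=0$. By Theorem \ref{thm:A},
\begin{equation}\label{f:x1}
r_0+q-\rho(x_1)\leq\df(V).
\end{equation}

Write $\xi=\delta_y$. The powers of $y$ form a relatively compact set, so one of the above affinoids $\operatorname{Sp}(B)\subset\mathfrak{X}$ contains all of them and $x_1$. The ring $B$ is a Dedekind domain. As $\delta_0\delta_{x_1}$ is good, so is $\delta_0\delta_x$ for all but finitely many $x\in\operatorname{Sp}(B)$. In particular $y^k$ is admissible for $k\gg0$.

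Let $W'_B$ be the family of the $W'_x$. Choose $s$ larger than the absolute values of its weights at $\bar\sigma$, and consider the finitely generated $B$-module
\[
\mathcal{T}=H^1\big(\Gamma,\ e_{\bar\sigma}\bD^+_{\mathrm{dif},m}(W'_B)/t^s\big).
\]
If $m$ is large enough in terms of $B$, then the fibre of $\mathcal{T}$ at every $x$ is $H^1(\Gamma,e_{\bar\sigma}\bD^+_{\mathrm{dif}}(W'_x)/t^s)$, and there is a natural map $H^1(L,W'_B)\to\mathcal{T}$ compatible with specialisation; see \cite[\S2]{Na}. At an admissible point this fibre is $\Fil^0\DdR(W'_x)$, and the map is $\exp^*$ up to a non-zero scalar. There are infinitely many admissible points in $\operatorname{Sp}(B)$. So $\mathcal{T}$ has rank $q$ and is locally free at each of them. At these points $H^1(G_{K,S},W'_B)$ is locally free as well and commutes with specialisation, by Lemma \ref{lem:generic}. Thus $\rho(x)$ is the rank at $x$ of a map of vector bundles, and $\rho(y^k)\geq\rho(x_1)$ for $k\gg0$. Now \eqref{f:PT} and \eqref{f:x1} give the upper bound, and Lemma \ref{lem:lower} gives the lower bound.

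(ii) By the above, $\delta_0\xi^k$ is good for all but finitely many $k\in\ZZ$. For these $k$, global duality gives
\[
\dim H^1_f(K,W_k)-\dim H^1_f(K,W_k^*(1))=t(W_k)-n .
\]
For $k\gg0$ we have $t(W_k)\leq n$, and the first group vanishes by (i). For $k\ll0$ we have $t(W_k)\geq n$, and the second group vanishes by (i) for $V^*(1)$ and Lemma \ref{lem:dual}.
\end{proof}

Theorem B(i) follows by exchanging $\sigma$ with $\bar\sigma$, or $\xi$ with $\xi^{-1}$, if necessary. Now suppose that $V$ is $L$-analytic at $p$, i.e., that all its weights at $\bar\sigma$ are zero. For an analytic character $\delta$ let $\Sel_{an}(V(\delta))\subseteq H^1(G_{K,S},V(\delta))$ be the space of those extensions which are $L$-analytic at $p$.

\begin{corollary}\label{cor:an}
We have $\dim\Sel_{an}(V(\delta_x))=\df(V)$ for all $x\in\mathfrak{X}$ outside a set which meets every affinoid in finitely many points.
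\end{corollary}

\begin{proof}
We apply the preceding proof to $V^*(1)$ with $\delta_0=1$ and $s=1$, so that $W'_x=V(\delta_x^{-1})$. An extension is $L$-analytic if and only if its class maps to zero in the fibre of $\mathcal{T}$. Hence $\dim\Sel_{an}(W'_x)$ takes a constant value $r$ outside a finite subset of $\operatorname{Sp}(B)$, and it is at least $r$ at admissible points. At $x_1$ this Selmer group is $H^1_f(K,W'_{x_1})$, which has the same dimension as $H^1_f(K,W_{x_1})$ by global duality. So $r\leq\df(V^*(1))=\df(V)$. At each admissible point it contains $H^1_f(K,W'_x)$, so $r\geq\df(V)$ by Lemma \ref{lem:lower}. Finally, $\operatorname{Sp}(B)$ may be taken arbitrarily large.
\end{proof}

\section{Even symmetric powers}\label{sec:sym}

Let $f$ be a non-CM newform of weight $\geq2$ and level prime to $p$, with $p$-adic representation $V_f$. For $m\geq0$ put $V_m=\Sym^{2m}V_f\otimes\det(V_f)^{-m}$. This is a self-dual representation of $G_\QQ$ with Hodge--Tate weights $-m,\dots,m$, on which complex conjugation has trace $(-1)^m$.

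\begin{lemma}\label{lem:NT}
Let $m\geq1$ and let $\theta$ be a Dirichlet character. Put $i=0$ if $\theta(-1)=(-1)^{m+1}$, and $i=1$ otherwise. Then $H^1_f(\QQ,V_m(\theta\cyc^i))=0$.
\end{lemma}

\begin{proof}
We use \cite[Thm.~A]{NT23}: if $r$ is attached to a regular algebraic, conjugate self-dual, cuspidal representation over a CM field $F$, and if $r(G_{F(\mu_{p^\infty})})$ is enormous, then $H^1_f(F^+,\operatorname{ad}r)=0$. Here complex conjugation acts on $\operatorname{ad}r$ by $X\mapsto-X^*$, where $X^*$ is the adjoint with respect to a symmetric pairing.

Let $F$ be an imaginary cyclotomic field over which $\theta$ becomes trivial. By \cite{NT21}, cyclic base change and \cite[Lem.~4.1.4]{CHT}, a twist $r$ of $\Sym^mV_f|_{G_F}$ is automorphic of this type. The Zariski closure of $r(G_{F(\mu_{p^\infty})})$ contains $\Sym^m\mathrm{SL}_2$. Each irreducible constituent of $\operatorname{ad}r$ contains a non-zero vector of weight zero for $\mathrm{SL}_2$, so this image is enormous; see \cite[\S2]{NT23}.

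Over $F$ we have $\operatorname{ad}r=\bigoplus_{l=0}^mV_l$. Over $F^+$ each summand is therefore $V_l$ or its twist by the quadratic character of $F/F^+$, and complex conjugation has trace $\pm1$ on it. The total trace is $-(m+1)$, so all these signs are $-1$. If $i=0$, it follows that $V_m(\theta)|_{G_{F^+}}$ is a summand of $\operatorname{ad}r$, whence $H^1_f(\QQ,V_m(\theta))=0$.

In this case $V_m(\theta)$ has $m$ positive weights, and complex conjugation fixes a subspace of dimension $m$. By global duality $H^1_f(\QQ,V_m(\theta^{-1})(1))$ vanishes as well. This gives the case $i=1$, since $\chi_{\mathrm{cyc}}/\cyc$ is an odd Dirichlet character.
\end{proof}

\begin{theorem}\label{thm:C}
Let $K$ be imaginary quadratic with $p$ inert. Assume that $V_f|_{G_{\Qp}}$ is absolutely indecomposable and that the ratio $\alpha/\beta$ of the eigenvalues of $\varphi$ on $\Dcris(V_f)$ is not a root of unity. Then for every $m\geq1$ the restriction $V$ of $V_m$ to $G_K$ is regular crystalline at $p$, and $\df(V)=0$.
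\end{theorem}

\begin{proof}
We enlarge $E$ so that it contains $\alpha$ and $\beta$. The eigenvalues of $\varphi^2$ are the distinct numbers $(\alpha/\beta)^{2l}$ with $|l|\leq m$, so $V$ is regular. Let $U$ be a $G_L$-stable subspace of dimension $u$, so that $h(U)=u$. We have to show that $r_U\leq u$.

Let $X,Y$ be eigenvectors of $\varphi$ in $\Dcris(V_f)$. By Remark \ref{rem:algebra}, $\Dcris(U)$ is spanned by $u$ of the monomials $X^lY^{2m-l}$. In particular $U$ is stable under $G_{\Qp}$. If the Hodge line of $\Dcris(V_f)$ were an eigenline, then both eigenlines would be weakly admissible and $V_f|_{G_{\Qp}}$ would decompose. So we may assume that it is spanned by $X+Y$. The filtration on $\Dcris(V_m)$ is then given by divisibility by powers of $X+Y$. By a Vandermonde determinant, no non-zero linear combination of $u$ monomials is divisible by $(X+Y)^u$. Hence $\Dcris(U)$ has the $u$ smallest filtration jumps, i.e., $U$ has the $u$ largest weights of $V$.

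By Lemma \ref{lem:semi}, $r_U$ is at most the generic dimension of $\Sel_U(V(\delta))$ for characters $\delta$ of $\Gamma^+$. By Shapiro's lemma this is $r^{(1)}+r^{(\omega_K)}$, where $\omega_K$ is the quadratic character of $K$ and $r^{(\theta)}$ is the generic dimension of the corresponding Selmer group of $V_m(\theta\delta)$ over $\QQ$. Here we enlarge $S$ so that it comes from $\QQ$ and contains the primes which ramify in $K$; this does not change the ranks.

For $\theta\in\{1,\omega_K\}$ let $i$ be as in Lemma \ref{lem:NT} and take $\delta=\cyc^i\chi$, with $\chi$ a character of $\Gamma^+$ of large finite order. Then all the relevant local groups $H^0$ and $H^2$ vanish, and so do the local groups $H^1$ at the primes of $S$ other than $p$. As $H^1_f(\QQ,V_m(\theta\delta))=0$, the Selmer group attached to $U$ injects into
\[
H^1(\Qp,U(\theta\delta))/H^1_f(\Qp,U(\theta\delta)).
\]
The dimension of this quotient is the number of weights $\leq0$ of $U(\theta\delta)$, which is at most $u-\min(u,m+i)$. By Lemma \ref{lem:semi} it bounds $r^{(\theta)}$. The characters $1$ and $\omega_K$ have opposite parity, so both values of $i$ occur. We obtain
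\[
r_U\leq2u-\min(u,m)-\min(u,m+1)=\max(0,\,2u-2m-1)\leq u ,
\]
because $u\leq2m+1$.
\end{proof}

\begin{remark}
The proof only uses that $V_m$ has $m$ positive weights, $m$ negative weights and the weight zero. The list $-m,\dots,m$ above is to be read in units of $k_f-1$, where $k_f$ is the weight of $f$.
\end{remark}

\begin{corollary}
Let $\mathsf{E}/\QQ$ be an elliptic curve without complex multiplication, $K$ an imaginary quadratic field, and $p$ an odd prime of good ordinary reduction which is inert in $K$. Let $m\geq1$ and let $\delta_0,\xi$ be as in Theorem B. For all but finitely many $k\in\ZZ$ the representation $W=\Sym^{2m}(V_p\mathsf{E})(-m)\otimes\delta_0\xi^k$ of $G_K$ satisfies
\[
\dim H^1_f(K,W)=\operatorname{ord}_{s=0}L(W^*(1),s).
\]
\end{corollary}

\begin{proof}
The eigenvalues $\alpha$ and $\beta$ have different valuations, and $V_p\mathsf{E}|_{G_{\Qp}}$ is non-split by \cite[Ch.~IV, A.2.4]{Se}. So Theorems \ref{thm:C} and \ref{thm:B} give \eqref{f:BK}. The $L$-function is automorphic by \cite{NT21}. For large $|k|$ either it or its dual is evaluated in the region of absolute convergence. Its order at $s=0$ is then determined by the archimedean factors in the functional equation, and it equals $\max(0,t(W)-n)$ with $n=2m+1$; see \cite{FPR}.
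\end{proof}

\appendix

\section{Specialisation}

We keep the notation of Section \ref{sec:Selmer}. The global and local Galois cohomology of a representation tensored with $\Lambda(\cG)$ is computed by a perfect complex, whose formation commutes with derived base change; see \cite[Prop.~1.6.5]{FK} and \cite{Ne}.

\begin{lemma}\label{lem:generic}
There is a non-zero $\mathfrak{f}\in\Lambda(\cG)$ with the following property. Consider the cohomology groups of $V\otimes\Lambda(\cG)$ and of its Tate dual over $G_{K,S}$ and over the $K_w$ with $w\in S$, and those of $U_v\otimes\Lambda(\cG)$ and $(V/U_v)\otimes\Lambda(\cG)$ and of their Tate duals over $K_v$, for all $U$. After inverting $\mathfrak{f}$, these groups and the kernels and images of the localisation maps between them are free and commute with base change.

In particular, if $\mathfrak{f}$ does not vanish at $\delta$, then $\dim\Sel_U(V(\delta))=r_U$, all the groups $H^0$ and all the local groups $H^2$ vanish at $\delta$, and $H^1(K_w,V(\delta))=0$ for $w\in S$ not dividing $p$.
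\end{lemma}

\begin{proof}
There are finitely many modules and maps to consider, and $\Lambda(\cG)$ is a noetherian domain. Choose $\mathfrak{f}$ such that all cohomology groups, kernels, images and cokernels become free. The decomposition group of every finite prime is infinite in $\Gamma^+$. Hence the groups $H^0$ and the local groups $H^2$ are torsion. By the local Euler characteristic formula, so are the local groups $H^1$ away from $p$.
\end{proof}

\begin{lemma}\label{lem:semi}
If $H^0(K_v,(V/U_v)(\delta))=0$ for all $v\mid p$, then $\dim\Sel_U(V(\delta))\geq r_U$. The same holds with $\QQ$ and $\Gamma^+$ in place of $K$ and $\cG$.
\end{lemma}

\begin{proof}
The mapping fibre of $R\Gamma(G_{K,S},V\otimes\Lambda(\cG))\to\bigoplus_{v\mid p}R\Gamma(K_v,(V/U_v)\otimes\Lambda(\cG))$ is a perfect complex. The dimension of the first cohomology of its derived fibres is upper semicontinuous. It equals $r_U$ at the generic point, and it equals $\dim\Sel_U(V(\delta))$ at $\delta$ under our assumption.
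\end{proof}

\end{document}
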